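\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Sine}{\mathrm{Sine}_\beta}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{\bfseries\Large Harish-Chandra integrals, logarithmic convexity\\ and bulk universality for coupled random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Harish-Chandra integrals are symmetric and logarithmically convex functions of the eigenvalues. We show that these two properties alone determine local eigenvalue statistics. Consider a log-gas, at any $\beta>0$, whose weight is symmetric and is logarithmically convex up to a Gaussian factor. We prove that each of its microscopic limits at a fixed energy is a $\Sine$ process of possibly random intensity, and that at most energies this intensity is the macroscopic density. Bulk universality follows for every real symmetric, complex Hermitian or quaternion self-dual random matrix with density $e^{-NU}$, provided only that the Hessian of $U$ is bounded above. In particular it holds for all polynomial multi-matrix models with bounded spectra, at arbitrary coupling. Further special cases are sums and products involving anti-symmetric and anti-self dual matrices, products of real matrices, and Wilson loops in lattice gauge theory.
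\end{abstract}

\section{Introduction}

For $x\in\R^N$ and an $N\times N$ Hermitian matrix $B$, write $\Delta_N(x)=\prod_{j<k}(x_k-x_j)$ and let $b_1,\dots,b_N$ be the eigenvalues of $B$. The Harish-Chandra/Itzykson--Zuber formula \cite{HC57,IZ80} evaluates an average over Haar measure,
\begin{equation}\label{HC}
\int_{\mathrm U(N)}e^{\Tr(U\diag(x)U^\dagger B)}\,dU=\prod_{j=1}^N\Gamma(j)\,\frac{\det[e^{x_jb_k}]_{j,k=1}^N}{\Delta_N(x)\Delta_N(b)} .
\end{equation}
Forrester, Ipsen, Liu and Zhang \cite{FILZ19} used its orthogonal and symplectic counterparts to compute the eigenvalue probability density function (PDF) of certain sums and products of real matrices. For special initial matrices they identified the result with a known determinantal ensemble, and so obtained the local statistics.

This route from a group integral to local statistics is narrow. No determinant is available for real symmetric matrices, or for several matrices coupled through a general polynomial. Even when there is a determinant, its asymptotics must be found separately for each model. Our purpose is to show that in the bulk of the spectrum the right-hand side of \eqref{HC} is not needed. The left-hand side is visibly a symmetric function of $x$, and its logarithm is convex by H\"older's inequality. These properties survive in all of the settings just mentioned, and they suffice.

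Fix $\beta>0$. For each $N$, let $(x_1,\dots,x_N)\in\R^N$ have a PDF proportional to
\begin{equation}\label{pdf}
|\Delta_N(x)|^\beta\,w_N(x),
\end{equation}
where $w_N\ge0$ is symmetric. We fix a bounded open interval $J$ and a constant $\Lambda>0$, and make one assumption.

\medskip\noindent\textbf{Condition (C).} \emph{Freeze any subset of the variables at points of $\R\setminus J$. As a function of the remaining variables, each ranging over $J$, the weight $w_N(x)e^{\Lambda N|x|^2/2}$ is either identically zero, or positive and logarithmically convex.}
\medskip

No relation is assumed between the weights for different $N$. Introduce the local process at energy $E$ and the empirical measure,
\[
\Pi_{N,E}=\sum_{j=1}^N\delta_{N(x_j-E)},\qquad \mu_N=\frac1N\sum_{j=1}^N\delta_{x_j}.
\]
Let $\Sine$ be the bulk limit of the Gaussian $\beta$-ensemble \cite{VV09}, scaled to unit intensity. For $\rho>0$ let $\Sine(\rho)$ be its image under $y\mapsto y/\rho$, and let $\Sine(0)$ be the empty process. When $\rho$ is random it is taken to be independent of $\Sine$. Throughout, $I\subset J$ is a compact interval and measures carry the vague topology.

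\begin{theorem}\label{T1}
Assume \textup{(C)}, and let $E_N\in I$ be any sequence of energies. The number of points of $\Pi_{N,E_N}$ in a bounded set has all its moments bounded in $N$. Every subsequential limit in law of $\Pi_{N,E_N}$ is $\Sine(\rho)$ for a random variable $\rho$ with $0\le\rho\le C(\beta,\Lambda,I,J)$.
\end{theorem}

The moment bounds show that the correlation functions also converge weakly. A random intensity cannot be excluded, since (C) is preserved under mixtures. The next theorem identifies the intensity. Its hypothesis on $\mu_N$ always holds along a subsequence.

\begin{theorem}\label{T2}
Assume \textup{(C)}, and suppose that $\mu_N$ converges in law to a possibly random measure $\mu$. Then $\mu$ almost surely has a bounded density $\varrho$ on $I$, and for each continuous $h\ge0$ of compact support,
\begin{equation}\label{e:T2}
\int_I\Big|\E\,e^{-\int h\,d\Pi_{N,E}}-\E\,e^{-\int h\,d\,\Sine(\varrho(E))}\Big|\,dE\longrightarrow0 .
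\end{equation}
Suppose in addition that $\mu$ is deterministic, and that $w_N(x)e^{-\Lambda N|x|^2/2}$ is logarithmically concave in the variables lying in $J$. Then $\varrho$ is continuous on $I$, and the integrand of \eqref{e:T2} tends to zero uniformly in $E$.
\end{theorem}

As usual, $\beta=1,2,4$ refers to real symmetric, complex Hermitian and quaternion self-dual matrices. The two theorems apply to these without any assumption of independence or invariance.

\begin{corollary}\label{C1}
Let $H$ be an $N\times N$ random matrix of class $\beta\in\{1,2,4\}$ with PDF $e^{-NU_N(H)}$. Suppose that $U_N(H)-\frac\Lambda2\Tr H^2$ is concave. Then the eigenvalues of $H$ satisfy \textup{(C)} for every $J$, so Theorems \ref{T1} and \ref{T2} apply.
\end{corollary}

\begin{corollary}\label{C2}
Let $V$ be any polynomial in $d$ non-commuting variables. Let $X_1,\dots,X_d$ be $N\times N$ matrices of class $\beta\in\{1,2,4\}$ with joint PDF proportional to
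\begin{equation}\label{mm}
\exp\big(-N\re\Tr V(X_1,\dots,X_d)\big)\prod_{k=1}^d\mathbf 1_{\|X_k\|<R}.
\end{equation}
Then the eigenvalues of each $X_k$ satisfy \textup{(C)} with $J=(-R,R)$, so Theorems \ref{T1} and \ref{T2} apply. The statements on limits in law remain true without the cut-off, provided $\P(\max_k\|X_k\|<R)\to1$.
\end{corollary}

Bulk universality is known for Wigner matrices \cite{Jo01,EPRSY10,TV11}, also at fixed energy \cite{BEYY16,LSY19}, for matrices with decaying correlations \cite{EKS19}, and for polynomials of Wigner matrices \cite{Poly26}. It is known for $\beta$-ensembles with regular potentials \cite{BEY14,Sh14,BFG15}, and Bourgade and Huang \cite{BH26} have recently characterised $\Sine$, for rational $\beta$, by its loop equations. For interacting matrices much less has been proved. Duits and Kuijlaars \cite{DK09} treated a complex two-matrix model with one quartic potential by Riemann--Hilbert analysis. The closest result to Corollary \ref{C2} is that of Figalli and Guionnet \cite{FG16}, who obtained universality, in the bulk and at the edge, for general polynomial interactions with a sufficiently small coupling constant. At strong coupling even the macroscopic behaviour of \eqref{mm} is not understood in general; see \cite{GMS22}. Theorem \ref{T1} needs no information about it. We make no claim about edge statistics.

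The main observation is that symmetry and convexity make the force on $x_i$ due to $w_N$ a \emph{monotone} function of $x_i$, up to a linear term. In the loop equation this gives the unknown term a sign. The sign bounds the density on every scale, and it forces the force to be microscopically constant wherever there are eigenvalues. The other tools are adapted from earlier work. Loop equations are obtained by a change of variables as in \cite{Jo98}; for their use at the microscopic scale see \cite{BMP22}. Translation invariance comes from a Mermin--Wagner argument \cite{FP81}, which Lebl\'e \cite{Le24} has applied to the two-dimensional one-component plasma. Conditioning on a block of particles and using convexity in the gaps goes back to \cite{BEY14}; see also \cite{EHL21}. Deducing concentration from the Pr\'ekopa--Leindler inequality is due to Maurey \cite{Ma91}. Universality in measure, as in \eqref{e:T2}, was proved by Lubinsky \cite{Lu12} for orthogonal polynomial ensembles with a fixed measure.

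In \S\ref{s2} we derive an approximate quadratic equation for the Stieltjes transform. In \S\ref{s3} it is used to show that microscopic limits are translation invariant and rigid. Theorem \ref{T1} is proved in \S\ref{s4}, and Theorem \ref{T2} in \S\ref{s5}. Hermitian special cases, including the two corollaries, occupy \S\ref{s6}. The matrix classes of \cite{FILZ19}, products and Wilson loops are treated in \S\ref{s7}.

\section{Consequences of convexity}\label{s2}

We write $w=w_N$, and $f$ for the PDF \eqref{pdf}. Constants $C,c>0$ depend only on $\beta$, $\Lambda$ and the intervals involved, unless otherwise stated.

\subsection{The force}

Convex functions are differentiable almost everywhere. Hence almost surely
\[
p_i=\frac1N\frac{\partial}{\partial x_i}\log w(x)
\]
exists for every $i$ with $x_i\in J$. If $x'$ is obtained from $x$ by moving points of $J$ to other points of $J$, then (C) gives
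\begin{equation}\label{basic}
w(x')\ge w(x)\exp\Big(N\sum_ip_i(x_i'-x_i)-\frac{\Lambda N}2|x'-x|^2\Big).
\end{equation}
Take for $x'$ the result of interchanging $x_i$ and $x_j$. Since $w(x')=w(x)$, we find that
\begin{equation}\label{mono}
(q_i-q_j)(x_i-x_j)\ge0,\qquad\text{where } q_i:=p_i+\Lambda x_i .
\end{equation}

\begin{lemma}\label{Lp}
For each compact $I'\subset J$ there is a constant $A$ such that, with probability at least $1-Ce^{-N}$, we have $|p_i|\le A$ whenever $x_i\in I'$.
\end{lemma}

\begin{proof}
Let $3\delta$ be the distance from $I'$ to $\R\setminus J$. Suppose $x_1\in I'$ and $p_1\ge A$, and move $x_1$ to $x_1+\delta s$ with $s\in[1,2]$. The function $t\mapsto\int_1^2\log|s-t|\,ds-\log|t|$ is bounded below. So \eqref{basic} and Jensen's inequality give
\[
\int_\R f(t,x_2,\dots,x_N)\,dt\ \ge\ \delta f(x)\exp\big(N(A\delta-2\Lambda\delta^2-C)\big).
\]
For large $A$, the conditional PDF of $x_1$ given the other points is therefore at most $\delta^{-1}e^{-2N}$ on the set in question. The case $p_1\le-A$ is symmetric, and a union bound over the indices completes the proof.
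\end{proof}

Let $\phi$ be a real, Lipschitz, piecewise smooth function with compact support in $J$. Write $\phi[x,y]=(\phi(x)-\phi(y))/(x-y)$ and $\phi[x,x]=\phi'(x)$, and define
\begin{align*}
S(\phi)&=\beta\sum_{i<j}\phi[x_i,x_j]+\sum_i\phi'(x_i)+N\sum_ip_i\phi(x_i),\\
Q(\phi)&=\sum_{i\le j}\phi[x_i,x_j]^2+N\sum_i\phi(x_i)^2 .
\end{align*}

\begin{lemma}\label{Lt}
Let $|t|\,\|\phi'\|_\infty\le\frac12$. Let $T_t$ act on each coordinate by $x\mapsto x+t\phi(x)$, and put $R_t=f(T_tx)\det DT_t(x)/f(x)$. Then $\E[F(T_tx)R_t]=\E F(x)$ for bounded $F$, and
\begin{equation}\label{R}
R_t\ge e^{tS(\phi)-Ct^2Q(\phi)}.\qquad\text{In particular,}\quad \E\,e^{tS(\phi)-Ct^2Q(\phi)}\le1 .
\end{equation}
\end{lemma}

\begin{proof}
The first claim is a change of variables. For \eqref{R}, apply \eqref{basic} to $w$. To the Jacobian and to the factors $1+t\phi[x_i,x_j]$ coming from $\Delta_N$, apply $\log(1+s)\ge s-s^2$, valid for $|s|\le\frac12$.
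\end{proof}

\subsection{A quadratic equation}

Choose compact intervals $I\subset I_1\subset I_2\subset J$, each in the interior of the next. Choose a smooth $a:\R\to[0,1]$, supported in $I_2$ and equal to $1$ near $I_1$. Let $\mathcal P$ be the event of Lemma \ref{Lp} for $I_2$. On $\mathcal P$, by \eqref{mono}, there is a non-decreasing right-continuous function $q$ on $I_2$ with $|q|\le C$ and $q(x_i)=q_i$. For $E\in I_1$ and $\im z>0$, set
\begin{gather*}
m(z)=\int\frac{d\mu_N(x)}{x-z},\qquad \omega_E(z)=m(z)-\frac{q(E)-\Lambda z}\beta,\\
D_E(z)=\frac2\beta\int a(x)\,\frac{q(x)-q(E)}{x-z}\,d\mu_N(x).
\end{gather*}
The sign on which everything rests is
\begin{equation}\label{sign}
\re D_E(E+i\eta)=\frac2\beta\int a(x)\,\frac{|q(x)-q(E)|\,|x-E|}{(x-E)^2+\eta^2}\,d\mu_N(x)\ \ge0 .
\end{equation}

\begin{proposition}\label{Pq}
There is an integer $\tau_0\ge3$ with the following property. Let $\re z\in I_1$ and $\im z=\eta=\tau/N$, with $\tau_0\le\tau\le N$. There is a random variable $\lambda(z)\ge1$ with $\P(\lambda(z)>t)\le Ce^{-t}$ such that on $\mathcal P$, for all $E\in I_1$,
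\begin{gather}
|\omega_E(z)^2-b_E(z)-D_E(z)|\le C\lambda(z)/\tau,\label{quad}\\
(\im m(z))^2\le C\big(1+\lambda(z)/\tau\big),\qquad |\re\omega_E(z)|\le C+\frac{C\lambda(z)}{\tau\im\omega_E(z)} .\label{ub}
\end{gather}
Here $b_E$ is analytic and bounded by $C$ in a fixed neighbourhood of the rectangle $I_1+i[0,1]$, and is real on the real axis.
\end{proposition}

\begin{proof}
Put $G(x)=1/(x-z)$, $\phi=aG$ and $\psi=(1-a)G$. The function $\psi$ is bounded and Lipschitz in $x$, uniformly for $z$ near the rectangle, and it is analytic in $z$. Since $\phi[x,y]=-G(x)G(y)-\psi[x,y]$, extending $S$ linearly to complex functions gives
\begin{equation}\label{loop}
m^2+\iint\psi[x,y]\,d\mu_Nd\mu_N=\frac2\beta\int(q-\Lambda x)\,aG\,d\mu_N+\mathcal E,
\end{equation}
where $\mathcal E=\frac{2}{\beta N^2}\big((1-\frac\beta2)\sum_i\phi'(x_i)-S(\phi)\big)$. Write
\[
q(x)-\Lambda x=(q(x)-q(E))+\beta\kappa-\Lambda(x-z),\qquad \kappa=(q(E)-\Lambda z)/\beta,
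\]
and complete the square. Then \eqref{loop} becomes $\omega_E^2=b_E+D_E+\mathcal E$, with
\[
b_E(z)=\kappa^2-2\kappa\int\psi\,d\mu_N-\iint\psi[x,y]\,d\mu_Nd\mu_N-\frac{2\Lambda}\beta\int a\,d\mu_N .
\]
This function has the stated properties.

To estimate $\mathcal E$, let $\theta$ be one of $\pm\re\phi$, $\pm\im\phi$, and take $t=c\eta/N$. As $\|\theta'\|_\infty\le C\eta^{-2}$, Lemma \ref{Lt} applies when $c$ is small. From $\sum_i|G(x_i)|^2=N\im m/\eta$ we get $t^2Q(\theta)\le C(1+(\im m)^2)$. Define
\[
\lambda(z)=1+\max_\theta\big(tS(\theta)-Ct^2Q(\theta)\big)_+,
\]
with $C$ as in \eqref{R}. Markov's inequality gives the tail bound, and
\begin{equation}\label{err}
|\mathcal E|\le C\big(\lambda(z)+(\im m)^2\big)/\tau .
\end{equation}

Now let $Z=\im\omega_E=\im m+\Lambda\eta/\beta$. Since $|\im b_E|\le C\eta$ and $|\im D_E|\le C\im m$, the imaginary part of the equation gives
\[
|\re\omega_E|\le C+|\mathcal E|/(2Z).
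\]
For $E=\re z$, the real part and \eqref{sign} then give
\[
Z^2\le(\re\omega_E)^2+C+|\mathcal E|\le C+\frac{|\mathcal E|^2}{2Z^2}+|\mathcal E| .
\]
Distinguishing whether or not $|\mathcal E|\le Z^2/2$, we conclude that $Z^2\le C+2|\mathcal E|$. For large $\tau_0$, \eqref{err} now yields the first bound in \eqref{ub}. Hence $|\mathcal E|\le C\lambda(z)/\tau$, and the other assertions follow.
\end{proof}

Off $\mathcal P$ we have $\im m\le N$. So $\im m(z)$ has bounded moments of all orders. Since $\mu_N([E-\eta,E+\eta])\le2\eta\im m(E+i\eta)$, and $I_1$ was arbitrary, it follows that
\begin{equation}\label{count}
\E\,\Pi_{N,E}([-r,r])^k\le C_kr^k\qquad(r\ge1),
\end{equation}
uniformly for $E$ in compact subsets of $J$. This proves the first assertion of Theorem \ref{T1}, and with it tightness.

\section{Properties of microscopic limits}\label{s3}

Fix $E_N\in I$, and write $y_i=N(x_i-E_N)$ and $\Pi_N=\Pi_{N,E_N}$. Pass to a subsequence along which $\Pi_N\to\Pi$ in law.

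\subsection{Translation invariance}

\begin{proposition}\label{Pstat}
The process $\Pi$ is stationary.
\end{proposition}

\begin{proof}
For large $L$, let $\chi(y)$ equal $1$ for $|y|\le L$, equal $2-\log|y|/\log L$ for $L\le|y|\le L^2$, and vanish otherwise. Take $\phi(x)=N^{-1}\chi(N(x-E_N))$. Divide the line into the shells $A_0=[-L,L]$ and $A_l=\{2^{l-1}L<|y|\le2^lL\}$, $l\ge1$. For $y\in A_l$ and $y'\in A_{l'}$ with $l\le l'$,
\[
|\chi[y,y']|\le\frac{C(1+l'-l)}{2^{l'}L\log L},
\]
and $\chi[y,y']=0$ if $l>1+\log_2L$. By \eqref{count}, $\E[\Pi_N(A_l)\Pi_N(A_{l'})]\le C2^{l+l'}L^2$. Therefore
\[
\E\,Q(\phi)\le\frac C{\log^2L}\sum_{l\le1+\log_2L}\ \sum_{l'\ge l}2^{l-l'}(1+l'-l)^2+\frac{CL^2}N\le\frac C{\log L}+\frac{CL^2}N .
\]

Let $N\to\infty$ and then $L\to\infty$. Then $Q(\phi)\to0$ in probability, and $\|\phi'\|_\infty\to0$. Using \eqref{R} with $\pm t$ for an arbitrarily large fixed $t$ shows that $S(\phi)\to0$ in probability. For fixed $s$, it follows that $R_s\ge1-o(1)$ in probability. Since $\E R_s=1$, we get $\E|R_s-1|\to0$. Thus the laws of $x$ and $T_sx$ become indistinguishable in total variation. On any fixed bounded set, and for large $L$, the map $T_s$ translates $\Pi_N$ by $s$.
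\end{proof}

By the ergodic theorem \cite{Ka21}, the limit
\[
\rho=\lim_{r\to\infty}\Pi([0,r])/r=\lim_{r\to\infty}\Pi([-r,0])/r
\]
exists almost surely and is translation invariant. On the event $\{\rho=0\}$ the process is empty, because $\E[\Pi([0,1]);\rho=0]=\E[\rho;\rho=0]=0$.

\subsection{Rigidity}

Let $\Gamma=\{u+i\tau:u,\tau\in\mathbb Z,\ \tau\ge\tau_0\}$ and $\lambda_N(\zeta)=\lambda(E_N+\zeta/N)$. Pass to a further subsequence and use the Skorokhod representation. We may then assume that the configurations are defined on one probability space, on which almost surely $\Pi_N\to\Pi$, the event $\mathcal P$ holds for all large $N$, and $\lambda_N(\zeta)$ converges for each $\zeta\in\Gamma$. By the Borel--Cantelli lemma,
\begin{equation}\label{lam}
\lim_N\lambda_N(\zeta)\le C_*\log|\zeta|\qquad(\zeta\in\Gamma).
\end{equation}
Here and below $C_*$ denotes a finite random constant. Put $\bar p_N=q(E_N)-\Lambda E_N$.

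\begin{proposition}\label{Prig}
Almost surely on $\{\rho>0\}$, we have $\rho\le C$ and the following hold.
\begin{enumerate}
\item[\textup{(i)}] For each $L$, $\max\{|p_i-\bar p_N|:|y_i|\le L\}\to0$ as $N\to\infty$.
\item[\textup{(ii)}] For $r\ge2$, $|\Pi([0,r])-\rho r|+|\Pi([-r,0])-\rho r|\le C_*\log^2r$.
\item[\textup{(iii)}] If $\pm L$ are not points of $\Pi$, then uniformly for $|y|\le L/2$,
\[
\sum_{|y_i|>L}\frac1{y_i-y}-\frac{\bar p_N}\beta\ \longrightarrow\ \lim_{L'\to\infty}\int_{L<|s|\le L'}\frac{d\Pi(s)}{s-y}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
We argue for a fixed outcome. Write $\omega_N(\zeta)$ and $D_N(\zeta)$ for $\omega_{E_N}$ and $D_{E_N}$ evaluated at $E_N+\zeta/N$. With $\delta_i=\frac2\beta a(x_i)(q_i-q(E_N))$, they are
\[
\omega_N(\zeta)=\sum_i\frac1{y_i-\zeta}-\frac{\bar p_N}\beta+\frac{\Lambda\zeta}{\beta N},\qquad D_N(\zeta)=\sum_i\frac{\delta_i}{y_i-\zeta}.
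\]
Since $\Pi$ is not empty, $\liminf\im\omega_N(i\tau_0)>0$. By \eqref{ub}, $\omega_N(i\tau_0)$ is then bounded. By \eqref{quad} and \eqref{sign},
\begin{equation}\label{dini}
\re D_N(i\tau_0)=\sum_i\frac{|\delta_i|\,|y_i|}{y_i^2+\tau_0^2}\le C_* .
\end{equation}

Suppose that, along a subsequence, $|\delta_i|\ge\varepsilon$ for some $i$ with $|y_i|\le L$. By monotonicity the same holds for all points of $I_1$ lying farther from $E_N$ on the same side. Since $\rho>0$, the sum of $1/|s|$ over the points of $\Pi$ on either side diverges. This contradicts \eqref{dini}, and (i) follows.

Next, $D_N(\zeta)-\re D_N(i\tau_0)\to0$ for each fixed $\zeta$. Indeed, the points with $|y_i|\le L$ contribute $o(1)$ by (i), and the others contribute at most $C_*(|\zeta|+\tau_0)/L$ by \eqref{dini}, once $L$ is large.

The functions $\omega_N$ map the upper half-plane to itself and are bounded at $i\tau_0$, so they form a normal family. Let $\omega$ be any subsequential limit. By \eqref{quad} and \eqref{lam} there is a \emph{real} number $b$ such that
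\begin{equation}\label{limq}
|\omega(\zeta)^2-b|\le C_*\log|\zeta|/\im\zeta\qquad(\zeta\in\Gamma).
\end{equation}
In particular $\omega(i\tau)$ is bounded, so the Nevanlinna representation of $\omega$ has no linear term. Thus
\[
\im\omega(\zeta)=\int\im\frac1{s-\zeta}\,d\Pi(s),\qquad \im\omega(i\tau)\to\pi\rho\quad(\tau\to\infty).
\]
Together with \eqref{ub} this gives $\rho\le C$. Together with \eqref{limq} it gives $b=-\pi^2\rho^2$. Since $|\omega+i\pi\rho|\ge\pi\rho$, we obtain
\begin{equation}\label{ll}
|\omega(\zeta)-i\pi\rho|\le C_*\log|\zeta|/\im\zeta
\end{equation}
on $\Gamma$. This extends to all $\zeta$ with $\im\zeta\ge\tau_0$, by Harnack's inequality and the bound $|\omega'|\le\im\omega/\im\zeta$.

By \eqref{ll}, $\Pi([u,u+1])\le C_*\log(2+|u|)$. It follows that
\[
\int_0^r\im\omega(u+i\tau_0)\,du=\pi\Pi([0,r])+O(C_*\log^2r).
\]
Deform the path of integration into the other three sides of a square of side $r$, and use \eqref{ll}. The same integral is then seen to be $\pi\rho r+O(C_*\log^2r)$. The negative half-line is treated in the same way, which proves (ii).

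By (ii), the limit $\lim_{L'}\int_{|s|\le L'}d\Pi(s)/(s-\zeta)$ exists, and it tends to $i\pi\rho$ as $\zeta=i\tau\to i\infty$. It has the same imaginary part as $\omega$, so by \eqref{ll} it equals $\omega$. Hence the whole sequence $\omega_N$ converges. Now remove the poles with $|y_i|\le L$. What remains is locally bounded off the rays $\{s\in\R:|s|\ge L\}$, because $\sum_i(1+y_i^2)^{-1}$ is bounded. Vitali's theorem gives (iii).
\end{proof}

\section{Identification of the limit}\label{s4}

We compare a block of $K$ consecutive points with a single reference measure, which depends only on $K$ and $\beta$. Its statistics need not be known in advance.

\subsection{A reference measure}

For $0<u<K+1$ let
\[
v(u)=u\log u+(K+1-u)\log(K+1-u),\qquad d(u)=\min(u,K+1-u).
\]
Let $\nu_K$ be the probability measure on the convex set
\[
\mathcal A=\{0<u_1<\dots<u_K<K+1:\ |u_j-j|\le K^{1/10}\text{ for all }j\}
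\]
with PDF proportional to $f_K(u)=\Delta_K(u)^\beta\exp(-\beta\sum_jv(u_j))$. Fix $r\ge1$ and a smooth function $O$ with compact support in $(0,\infty)^r$. With $g_j=u_{j+1}-u_j$, put
\[
F_K(u)=\frac1K\sum_{j=1}^{K-r}O(g_j,\dots,g_{j+r-1}),
\]
and let $M_K(O)$ be a median of $F_K$ under $\nu_K$.

\begin{lemma}\label{Lc}
There is $c=c(O,\beta)>0$ such that $\nu_K(|F_K-M_K(O)|\ge\varepsilon)\le4e^{-c\varepsilon^2K}$ for all $\varepsilon>0$.
\end{lemma}

\begin{proof}
For $u,u'\in\mathcal A$, let $t_j=\min(1,|\log(g_j/g_j')|)$. Then $|F_K(u)-F_K(u')|\le C_OK^{-1}\sum_jt_j$. Every factor of $f_K$ is logarithmically concave, and
\[
\frac{g_j+g_j'}{2\sqrt{g_jg_j'}}=\cosh\Big(\frac12\log\frac{g_j}{g_j'}\Big)\ge e^{t_j^2/10}.
\]
So if $|F_K(u)-F_K(u')|\ge\varepsilon$, the Cauchy--Schwarz inequality gives
\[
f_K\Big(\frac{u+u'}2\Big)\ge e^{c\varepsilon^2K/2}\sqrt{f_K(u)f_K(u')} .
\]
The Pr\'ekopa--Leindler inequality states that $h(\frac{u+u'}2)\ge\sqrt{h_1(u)h_2(u')}$ for all $u,u'$ implies $(\int h)^2\ge\int h_1\int h_2$. It yields
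\[
\nu_K(F_K\le M_K)\,\nu_K(F_K\ge M_K+\varepsilon)\le e^{-c\varepsilon^2K}.
\]
The lower tail is handled in the same way.
\end{proof}

\subsection{Comparison with the reference measure}

Relabel the points of $\Pi_N$ increasingly, so that $y_0$ is the first positive one. Let $\ell=y_{K+1}-y_0$, and introduce the coordinate $u=(K+1)(y-y_0)/\ell$, with inverse $y(u)$. The points $y_1,\dots,y_K$ become $u_1,\dots,u_K$. For a real number $\bar p$, define
\[
\Phi(u)=\frac{\bar p}\beta\,y(u)+\sum_{k\notin\{1,\dots,K\}}\log|y(u)-y_k|,\qquad e(u)=\Phi(u)+v(u).
\]
The function $\Phi$ is concave on $(0,K+1)$. Let $\mathcal G_{K,N}$ be the event that $y_0,\dots,y_{K+1}$ exist and correspond to points of $J$, that $(u_1,\dots,u_K)\in\mathcal A$, and that for some $\bar p$,
\begin{equation}\label{good}
K\ell\max_{1\le j\le K}|p_j-\bar p|+\frac{\Lambda K\ell^2}N\le1,\qquad |e'(u)|\le\frac{K^{1/10}}{d(u)}\quad(0<u<K+1).
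\end{equation}

\begin{lemma}\label{Ld}
For $K\ge K_0(\beta)$, every $N$ and every Borel set $B\subset\mathcal A$,
\[
\P\big(\mathcal G_{K,N},\ (u_1,\dots,u_K)\in B\big)\le e^{\sqrt K}\nu_K(B).
\]
\end{lemma}

\begin{proof}
Condition on all points other than $y_1,\dots,y_K$. Moving these $K$ points inside $(y_0,y_{K+1})$ does not change the labelling. So their conditional PDF, which we call $\hat f$, is proportional to \eqref{pdf}. Let $u$ be a configuration for which $\mathcal G_{K,N}$ holds. By \eqref{basic} and the first part of \eqref{good}, every other ordered configuration $u'$ satisfies
\begin{equation}\label{ratio}
\frac{\hat f(u')}{\hat f(u)}\ge\frac{f_K(u')}{f_K(u)}\exp\Big(-1-\beta\sum_j\big(e(u_j)-e(u_j')\big)\Big).
\end{equation}
We use this for $u'=(1-K^{-3})u''+K^{-3}(1,\dots,K)$ with $u''\in\mathcal A$. Then $u'\in\mathcal A$ and $d(u_j')\ge K^{-3}$. Moreover $f_K(u')\ge cf_K(u'')$, and the Jacobian of $u''\mapsto u'$ is at least $c$.

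Consider first the indices with $d(j)\ge2K^{1/10}$. By \eqref{good}, each has $|e(u_j)-e(u_j')|\le4K^{1/5}/d(j)$. There are $O(K^{1/10})$ other indices, and we claim that each has $e(u_j)-e(u_j')\le CK^{1/10}\log K$. If $d(u_j)\ge K^{-3}$, this follows by integrating \eqref{good}. Otherwise let $u_*$ be the point nearest to $u_j$ with $d(u_*)=K^{-3}$. Concavity of $\Phi$ gives $\Phi(u_j)\le\Phi(u_*)+K^{-3}|\Phi'(u_*)|$. Hence $e(u_j)\le e(u_*)+CK^{1/10}$, and the claim follows from the previous case.

The sum in \eqref{ratio} is thus at most $CK^{1/5}\log K$. Integrate over $u''\in\mathcal A$ and use $\int\hat f=1$. For large $K$ this gives $\hat f(u)\le e^{\sqrt K}f_K(u)/\int_{\mathcal A}f_K$.
\end{proof}

\begin{lemma}\label{Lg}
Almost surely on $\{\rho>0\}$, for each sufficiently large $K$, the event $\mathcal G_{K,N}$ holds for all sufficiently large $N$.
\end{lemma}

\begin{proof}
Implied constants may depend on the outcome, but not on $K$ or $N$. Choose $L\in[K^2,2K^2]$ with $\pm L$ not points of $\Pi$. By Proposition \ref{Prig}(ii), for large $N$ the counting function of $\Pi_N$ on $[-L,L]$ differs from that of $\rho\,dy$ by $O(\log^2K)$. Hence
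\[
\frac{\rho\ell}{K+1}=1+O\Big(\frac{\log^2K}K\Big),\qquad u_j=j+O(\log^2K).
\]
So $(u_1,\dots,u_K)\in\mathcal A$. Take $\bar p=\bar p_N$. The first part of \eqref{good} follows from Proposition \ref{Prig}(i).

Now let $y_0<y<y_{K+1}$. By Proposition \ref{Prig}(ii) and (iii), for large $N$,
\[
\frac{\bar p_N}\beta-\sum_{|y_k|>L}\frac1{y_k-y}=O(1/K).
\]
Integration by parts against the counting function gives
\[
\sum_{|y_k|\le L,\ k\notin\{1,\dots,K\}}\frac1{y_k-y}=\rho\log\frac{y-y_0}{y_{K+1}-y}+O\Big(\frac{\log^2K}{\min(y-y_0,\,y_{K+1}-y)}\Big).
\]
The logarithm on the right is $v'(u)$, and $|v'(u)|\le(K+1)/d(u)$. Therefore $\Phi'(u)=-v'(u)+O(\log^2K/d(u))$. For large $K$ this is the second part of \eqref{good}.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}

By Lemmas \ref{Lc} and \ref{Ld}, for all $N$,
\[
\P\big(\mathcal G_{K,N},\ |F_K-M_K(O)|\ge\varepsilon\big)\le4e^{\sqrt K-c\varepsilon^2K}.
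\]
By Fatou's lemma, the same bound holds for the probability that this event occurs for all large $N$. The bound is summable in $K$. For fixed $K$, the points $y_0,\dots,y_{K+1}$ converge to the corresponding points of $\Pi$, whose gaps we denote by $\gamma_j$. So Lemma \ref{Lg} and the Borel--Cantelli lemma show that, almost surely on $\{\rho>0\}$,
\begin{equation}\label{freq}
\frac1K\sum_{j=1}^KO(\rho\gamma_j,\dots,\rho\gamma_{j+r-1})-M_K(O)\longrightarrow0\qquad(K\to\infty).
\end{equation}
The numbers $M_K(O)$ do not depend on the ensemble.

To identify their limit, apply \eqref{freq} to the Gaussian $\beta$-ensemble at $E=0$, which satisfies (C). Its local limit is a dilation of $\Sine$ \cite{VV09}. The process $\Sine$ is stationary and simple, and its asymptotic density is $1$ almost surely \cite{VV09,KVV12,VV17}. Let $P_0$ be the law of its gap sequence under the Palm measure, a stationary law on $(0,\infty)^{\mathbb Z}$ of mean $1$. By the ergodic theorem the average in \eqref{freq} converges almost surely for $\Sine$. By \eqref{freq} its limit is deterministic, and so
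\[
M_K(O)\longrightarrow\int O\,dP_0 .
\]

Return to a general $\Pi$, and let $O$ run through a countable dense family, for all $r$. Almost surely on $\{\rho>0\}$, the empirical measures of the shifts of the sequence $(\rho\gamma_j)$ converge weakly to $P_0$. The empirical mean gap converges to $1$, so the gaps are uniformly integrable under these measures. For continuous $h\ge0$ of compact support, define
\[
\Psi(g)=\int_0^{g_0}\exp\Big(-\sum_kh(t_k-s)\Big)\,ds,\qquad t_0=0,\quad t_{k+1}-t_k=g_k .
\]
This function is bounded by $g_0$ and is continuous $P_0$-almost everywhere. So its empirical averages converge to $\int\Psi\,dP_0$. By the Palm inversion formula \cite{Ka21}, this means that
\[
\lim_{R\to\infty}\frac1R\int_0^R\exp\Big(-\int h(\rho(y-s))\,d\Pi(y)\Big)\,ds=\E\,e^{-\int h\,d\,\Sine}.
\]
Multiply by a bounded function of $\rho$ that vanishes at $0$, and take expectations. By Proposition \ref{Pstat}, the expectation of the integrand does not depend on $s$. Hence, conditionally on $\rho>0$, the dilation of $\Pi$ by $\rho$ is independent of $\rho$ and has the law $\Sine$. On $\{\rho=0\}$ the process is empty, and $\rho\le C$ by Proposition \ref{Prig}. \qed

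\section{The intensity and the spacings}\label{s5}

\subsection{Proof of Theorem \ref{T2}}

Let $N\to\infty$ in \eqref{ub} with $z$ fixed. This shows that the Poisson integral of $\mu$ is bounded by a constant above $I_1$, so $\mu$ has a bounded density on $I$.

Write $\rho_{N,\eta}(E)=\pi^{-1}\im m(E+i\eta)$. We compare the scales $\tau/N$ and $\eta$, where $\tau\ge\tau_0$ and $\tau/N\le\eta\le1$. On the closed upper half-plane, $\im\omega=((|\omega^2|-\re\omega^2)/2)^{1/2}$ is a H\"older continuous function of $\omega^2$, with exponent $\frac12$. So \eqref{quad} gives, on $\mathcal P$,
\begin{equation}\label{two}
|\rho_{N,\tau/N}(E)-\rho_{N,\eta}(E)|^2\le C\Big(\eta+T(E)+\frac{\lambda(E+i\tau/N)}\tau+\frac{\lambda(E+i\eta)}{N\eta}\Big),
\end{equation}
where
\[
T(E)=\int_{I_2}|q(x)-q(E)|\,k(|x-E|)\,d\mu_N(x),\qquad k(s)=\frac\eta{(s+1/N)(s+\eta)} .
\]
Express $|q(x)-q(E)|$ as the $dq$-measure of the interval between $x$ and $E$. Fubini's theorem gives
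\[
\int_IT(E)\,dE\le2\int_{I_2}dq(t)\int_0^\infty k(s)\,\mu_N\big(I_2\cap[t-s,t+s]\big)\,ds .
\]
The total mass of $dq$ is at most $C$. Covering $I_2$ by intervals of length $s+1/N$ and using \eqref{count} with $k=2$, we find
\[
\E\sup_t\mu_N\big(I_2\cap[t-s,t+s]\big)\le C(s+1/N)^{1/2}.
\]
Hence $\E[\int_IT(E)\,dE;\mathcal P]\le C\sqrt\eta$, and \eqref{two} yields
\begin{equation}\label{L1}
\limsup_{N\to\infty}\int_I\E\,|\rho_{N,\tau/N}(E)-\rho_{N,\eta}(E)|\,dE\le C(\eta^{1/4}+\tau^{-1/2}).
\end{equation}

Let $\mathcal L(r)=\E\exp(-\int h\,d\,\Sine(r))$, a bounded continuous function of $r\ge0$. Suppose $\Pi_{N,E_N}\to\Sine(\rho)$. By \eqref{count}, $\rho_{N,\tau/N}(E_N)$ converges in law to the Poisson integral of $\Sine(\rho)$ at $i\tau$. As $\tau\to\infty$, the latter tends to $\rho$ in $L^1$, uniformly over $0\le\rho\le C$. Since Theorem \ref{T1} applies to every sequence of energies, it follows that
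\[
\lim_{\tau\to\infty}\limsup_{N\to\infty}\ \sup_{E\in I}\Big|\E\,e^{-\int h\,d\Pi_{N,E}}-\E\,\mathcal L\big(\rho_{N,\tau/N}(E)\big)\Big|=0 .
\]
On the other hand, $\rho_{N,\eta}(E)$ converges in law to the Poisson integral of $\mu$ at $E+i\eta$. As $\eta\to0$, this tends to $\varrho(E)$ for almost every $E$. Combining these facts with \eqref{L1} proves \eqref{e:T2}.

Under the additional hypothesis, \eqref{basic} also holds with the inequality and the sign of $\Lambda$ reversed. The argument for \eqref{mono} then shows that $q$ can be chosen with Lipschitz constant $2\Lambda$. By the Cauchy--Schwarz inequality, $T(E)\le C(\eta\,\rho_{N,\eta}(E))^{1/2}$. So \eqref{L1} holds with $\sup_{E\in I}$ in place of the integral. In particular the Poisson integrals of $\mu$ converge uniformly on $I$ as $\eta\to0$. Thus $\varrho$ is continuous, and all the limits above are uniform in $E$. \qed

\subsection{Ratios of consecutive spacings}

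The following statistic needs no unfolding, and so has a deterministic limit whatever the macroscopic behaviour. Order the points increasingly and let $r_j=(x_{j+1}-x_j)/(x_j-x_{j-1})$, with $r_1=r_N=1$.

\begin{corollary}
Assume \textup{(C)}. Let $O$ be bounded and continuous on $(0,\infty)$, and let $\bar O=\int O(g_1/g_0)\,dP_0$ be its mean for $\Sine$. Then
\[
\E\Big|\frac1N\sum_{j:\,x_j\in I}\big(O(r_j)-\bar O\big)\Big|\longrightarrow0 .
\]
\end{corollary}

\begin{proof}
Let $X_L(E)$ be $L^{-1}$ times the sum of $O(r_j)-\bar O$ over the points with $N(x_j-E)\in[0,L]$. By \eqref{count}, the quantity in the statement is at most $\int_I\E|X_L(E)|\,dE+O(L/N)$. By Theorem \ref{T1} and \eqref{count}, $\limsup_N\sup_E\E|X_L(E)|$ is at most the supremum of the corresponding expectations for $\Sine(\rho)$, over $0\le\rho\le C$. This tends to zero as $L\to\infty$, because the empirical gap measures of $\Sine$ converge to $P_0$.
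\end{proof}

\section{Special cases for Hermitian matrices}\label{s6}

All of the applications rest on one fact: by H\"older's inequality, an integral of logarithmically convex functions is logarithmically convex.

\subsection{General densities: proof of Corollary \ref{C1}}

By Weyl's integration formula, the eigenvalue PDF of $H$ is \eqref{pdf} with
\begin{equation}\label{weyl}
w_N(x)=\int\exp\big(-NU_N(\Omega\diag(x)\Omega^\dagger)\big)\,d\Omega .
\end{equation}
The integral is over the orthogonal, unitary or unitary symplectic group, so $w_N$ is symmetric. The map $x\mapsto\Omega\diag(x)\Omega^\dagger$ is a linear isometry. Hence each integrand becomes logarithmically convex on multiplication by $e^{\Lambda N|x|^2/2}$, and so does $w_N$. \qed

\medskip
The hypothesis is met by Wigner matrices whose normalised entries have densities $e^{-v}$ with $v''\le C$. It is met by $H_0+\sqrt t\,Y$, where $t>0$ is fixed, $Y$ is a GOE, GUE or GSE matrix with spectrum of order one, and $H_0$ is an arbitrary independent random matrix. It is also preserved when $U_N$ is changed by any function whose Hessian is bounded above, however strongly that function couples the entries.

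\subsection{Multi-matrix models: proof of Corollary \ref{C2}}

Fix $X_2,\dots,X_d$ of norm less than $R$. The second derivative of $\Tr V$ with respect to $X_1$, in the direction $H$, is a finite sum of terms $\Tr(PHP'H)$. Here $P$ and $P'$ are monomials in the matrices, and
\[
|\Tr(PHP'H)|\le\|P\|\,\|P'\|\,\Tr H^2 .
\]
So on the convex set $\|X_1\|<R$, the function $\re\Tr V-\frac\Lambda2\Tr X_1^2$ is concave for some $\Lambda=\Lambda(V,R)$. Integrating over $X_2,\dots,X_d$, and over $\Omega$ as in \eqref{weyl}, gives (C). For the last assertion, conditioning on an event whose probability tends to one does not change limits in law. \qed

\medskip
The same proof allows $V$ to contain deterministic matrices of bounded norm. If there are no such matrices and $\re\Tr V$ is convex, then $w_N$ is logarithmically concave by Pr\'ekopa's theorem. The second part of Theorem \ref{T2} then applies whenever $\mu$ is deterministic.

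For bilinear couplings no bound on the norms is needed. Consider any normalisable PDF proportional to
\[
\exp\Big(-N\sum_k\Tr V_k(X_k)+N\sum_{j<k}c_{jk}\Tr X_jX_k\Big),\qquad V_k\in C^2(\R).
\]
The weight for $X_1$ is $e^{-N\sum_iV_1(x_i)}$ times a positive mixture of the group integrals on the left of \eqref{HC}, or of their real or quaternion analogues. The mixture is logarithmically convex and is finite almost everywhere, hence finite everywhere. So (C) holds for every $J$. This covers the two-matrix model, matrix chains and the Potts models, for $\beta=1,2,4$ and all values of the couplings. An external source $N\Tr AX_1$, with any Hermitian $A$ of the same class, may be added to the exponent.

\section{Special cases for other matrix classes}\label{s7}

\subsection{Anti-symmetric and anti-self dual matrices}

Let $H$ be Hermitian anti-symmetric of size $2N$ or $2N+1$, or Hermitian anti-self dual of size $2N$. Suppose that it has PDF $e^{-NU_N}$, with the Hessian of $U_N$ bounded above uniformly in $N$. Its positive eigenvalues have the PDF \eqref{pdf} with $\beta=2$ and
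\[
w_N(x)=\prod_{i<j}(x_i+x_j)^2\prod_ix_i^{2\epsilon}\int e^{-NU_N(\Omega H_x\Omega^\dagger)}\,d\Omega\qquad(x_i>0).
\]
Here $H_x$ is the normal form, which is linear in $x$. We have $\epsilon=0$ in the even anti-symmetric case and $\epsilon=1$ otherwise. If the closure of $J$ lies in $(0,\infty)$, the logarithm of the two products has Hessian at least $-CN$ in the variables belonging to $J$. So (C) holds, and the local statistics away from the origin are those of the GUE.

This includes the sums $\Omega A\Omega^T+XBX^T+\sqrt t\,Y$ of \cite[Theorem 1.1]{FILZ19} and their odd and anti-self dual analogues. The Gaussian term is to be scaled to have spectrum of order one, while $A$ and $B$ are arbitrary. The same argument applies to the singular values of real or complex square matrices.

\subsection{Products}

Let $X$ be a $2N\times2N$ real standard Gaussian matrix. Let $B$ be an independent invertible Hermitian anti-symmetric matrix, with any distribution and any scaling in $N$. Given the positive eigenvalues $b_k$ of $B$, those of $XBX^T$ have PDF proportional to
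\[
\Delta_N(x)\prod_{i<j}(x_i+x_j)\,\det[e^{-x_j/b_k}]_{j,k=1}^N
\]
by \cite[Proposition 4.2]{FILZ19}. Reading \eqref{HC} from right to left, this is \eqref{pdf} with $\beta=2$ and
\[
w_N(x)=c(b)\prod_{i<j}(x_i+x_j)\int_{\mathrm U(N)}e^{-\Tr(U\diag(x)U^\dagger\diag(b)^{-1})}\,dU,\qquad c(b)>0 .
\]
Coincident $b_k$ are covered by continuity. Averaging over $b$ gives (C) for every $J$ with closure in $(0,\infty)$. Hence Theorems \ref{T1} and \ref{T2} hold, with $\beta=2$, for
\[
X_M\cdots X_1(iA)X_1^T\cdots X_M^T .
\]
Only $X_M$ need be Gaussian and independent of the rest. The other factors and the anti-symmetric matrix $A$ may be arbitrary invertible real matrices.

Without the anti-symmetric factor there is no determinant, but nothing else changes. Let $X$ be an $N\times N$ real standard Gaussian matrix, let $Y$ be independent and invertible, and put $\Sigma=Y^TY$. The squared singular values of $XY$ have the PDF \eqref{pdf} with $\beta=1$ and
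\[
w_N(x)=\prod_ix_i^{-1/2}\ \E\Big[(\det\Sigma)^{-N/2}\int_{\mathrm O(N)}e^{-\frac12\Tr(\Omega\diag(x)\Omega^T\Sigma^{-1})}\,d\Omega\Big]\qquad(x_i>0).
\]
So (C) holds away from the origin, and the local statistics are those of the GOE.

\subsection{Wilson loops}

Consider $\mathrm U(N)$ lattice gauge theory on a finite box in $\mathbb Z^d$. Its density with respect to Haar measure on the links is proportional to $\exp(Nb\sum_P\re\Tr U_P)$, where the sum is over plaquettes and $b$ is any fixed coupling. Let $W$ be the holonomy of a loop that traverses some link exactly once.

Given the other links, $W$ has density proportional to $\exp(N\re\Tr WY)$ for a matrix $Y$ with $\|Y\|\le2(d-1)|b|$. Its eigenangles $x_j\in(-\pi,\pi)$ therefore have the PDF \eqref{pdf} with $\beta=2$, where $w_N$ is a mixture of the functions
\[
\prod_{i<j}\Big(\frac{\sin\frac12(x_i-x_j)}{x_i-x_j}\Big)^2\exp\big(N\re\Tr\Omega\diag(e^{ix})\Omega^\dagger Y\big).
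\]
If the closure of $J$ lies in $(-\pi,\pi)$, the logarithm of each has Hessian at least $-CN$ in the variables belonging to $J$. The position of the cut at $\pm\pi$ is arbitrary. Thus Theorems \ref{T1} and \ref{T2} hold for the spectrum of the Wilson loop, in every dimension and at every coupling.

\end{document}
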